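\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\A}{\mathcal A}
\newcommand{\Abar}{\overline{\mathcal A}}
\newcommand{\M}{\mathcal M}
\newcommand{\Mbar}{\overline{\mathcal M}}
\newcommand{\J}{\mathcal J}
\newcommand{\G}{\mathcal G}
\newcommand{\EE}{\mathbb E}
\newcommand{\HH}{\mathbb H}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\R}{\mathsf R}
\newcommand{\CH}{\mathsf{CH}}
\newcommand{\Co}{\mathsf H}
\newcommand{\Alg}{\mathsf{Alg}}
\newcommand{\taut}{\mathsf{taut}}
\newcommand{\Tor}{\mathsf{Tor}}
\newcommand{\ct}{\mathrm{ct}}
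\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Sym}{Sym}

\title[]{The top Hodge class, transvections,\\ and the homomorphism conjecture for $\mathcal A_g$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\baselineskip=16pt

\begin{abstract}
Let $\taut:\CH^*(\A_g)\to\R^*(\A_g)$ be the tautological projection for the moduli space of principally polarized abelian varieties. Canning, Drakengren, Feusi, Holmes, Iribar L\'opez, Nesterov, Oprea, Pandharipande, Schmitt, and Sun showed, with the help of a computer, that $\taut$ respects the product of the Torelli cycle with $[\A_2\times\A_{g-2}]$ for $g\leq 8$ and with $[\A_3\times\A_3]$. We give a short proof in which no intersection number is computed. The proof applies to any two cycles and to every $g$, so it also establishes their conjecture that $\taut$ is a homomorphism of $\QQ$-algebras.

The main observation is that, on a level cover, $\lambda_g$ is supported on a part of the boundary where a given transvection acts trivially in cohomology. Consequently, the $\lambda_g$-pairing does not distinguish a cycle from its Hecke translates, and we can average.
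\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Tautological classes and tautological projection}\label{s:taut}
We work over $\CC$, and Chow rings have rational coefficients. For $g\geq1$, denote by $\A_g$ the moduli stack of principally polarized abelian $g$-folds, by $\EE$ its Hodge bundle, and by
$$\R^*(\A_g)\subset\CH^*(\A_g)$$
the subalgebra generated by the classes $\lambda_i=c_i(\EE)$.

The Hodge bundle extends to every toroidal compactification $\Abar_g$. Canning, Molcho, Oprea, and Pandharipande \cite[Theorem 3]{CMOP} proved
\begin{equation}\label{eq:boundary}
\lambda_g\big|_{\Abar_g\smallsetminus\A_g}=0\,.
\end{equation}
As a result, the evaluation
$$\epsilon:\CH^*(\A_g)\to\QQ\,,\qquad \epsilon(\alpha)=\int_{\Abar_g}\overline\alpha\cdot\lambda_g\,,$$
depends neither on the lift $\overline\alpha$ of $\alpha$ nor on the compactification. It is zero outside codimension $\binom g2$. By van der Geer's description of $\R^*(\A_g)$ \cite{vdG}, the \emph{$\lambda_g$-pairing} $(\alpha,\beta)\mapsto\epsilon(\alpha\cdot\beta)$ is nondegenerate on $\R^*(\A_g)$.

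\begin{definition}[\cite{CMOP}]\label{d:taut}
The \emph{tautological projection} $\taut:\CH^*(\A_g)\to\R^*(\A_g)$ is the linear map characterized by
$$\epsilon(\taut(\alpha)\cdot\delta)=\epsilon(\alpha\cdot\delta)\quad\text{for all }\delta\in\R^*(\A_g)\,.$$
\end{definition}

\subsection{The homomorphism property}
Following Iribar L\'opez \cite{IL}, we say that two classes $\alpha,\beta\in\CH^*(\A_g)$ have the \emph{homomorphism property} if
$$\taut(\alpha\cdot\beta)=\taut(\alpha)\cdot\taut(\beta)\,.$$
He established the property when both classes are supported on the locus of non-simple abelian varieties. Further cases involve the Torelli cycle
$$[\J_g]=\Tor_*[\M_g^{\ct}]\,,\qquad \Tor:\M_g^{\ct}\to\A_g\,,$$
and the product cycles $[\A_r\times\A_{g-r}]$, defined by pushforward along the product maps. The pair $([\J_g],[\A_1\times\A_{g-1}])$ is treated in \cite{COP,IL}. In \cite{ILPT}, the second class is allowed to be any locus of abelian varieties containing an elliptic curve of fixed degree. A theorem of Feusi, Iribar L\'opez, and Nesterov, stated in \cite[Section 1.4]{CDF}, covers all pairs in which one class is supported on such loci.

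The next cases are the main result of Canning, Drakengren, Feusi, Holmes, Iribar L\'opez, Nesterov, Oprea, Pandharipande, Schmitt, and Sun.

\begin{thm}[{\cite[Theorem 7]{CDF}}]\label{t:source}
The following pairs have the homomorphism property:
\begin{enumerate}
\item[\textnormal{(i)}] $([\J_g],[\A_2\times\A_{g-2}])$ for $2\leq g\leq 8$,
\item[\textnormal{(ii)}] $([\J_6],[\A_3\times\A_3])$.
\end{enumerate}
\end{thm}

Their proof calculates the Torelli pullback of the product cycle. Excess intersection theory, together with a reducedness theorem of Drakengren \cite{Dra}, writes the pullback as a sum over colored trees (2569 of them when $g=8$). For (i), a wall-crossing formula for unramified maps gives a second expression. Both are evaluated by computer, one genus at a time.

\subsection{Results}
Theorem \ref{t:source} becomes easier when the particular cycles are forgotten. We prove the following statement, which is \cite[Conjecture 8]{CDF}.

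\begin{thm}\label{t:main}
For every $g\geq1$, the projection $\taut:\CH^*(\A_g)\to\R^*(\A_g)$ is a homomorphism of $\QQ$-algebras.
\end{thm}

In particular, Theorem \ref{t:source} holds, and (i) holds for all $g\geq2$. The geometric content of the proof is a symmetry of $\lambda_g$. For $N\geq3$, let $\Abar_g(N)$ be the nonsingular toroidal compactification of the level $N$ cover of $\A_g$ fixed in Section \ref{s:toroidal}.

\begin{thm}\label{t:inv}
The group $\Sp_{2g}(\ZZ)$ acts trivially on the ideal
$$\lambda_g\cdot\Co^*(\Abar_g(N),\QQ)\subset\Co^*(\Abar_g(N),\QQ)\,.$$
\end{thm}

Theorem \ref{t:inv} is proven in Section \ref{s:level}. Theorem \ref{t:main} is deduced in Section \ref{s:hecke} in two steps. Since $\Sp_{2g}(\QQ)$ is simple modulo its center, Theorem \ref{t:inv} forces the $\lambda_g$-pairing to be Hecke invariant in each argument separately. Averaging over Hecke translates then leaves only invariant differential forms, and these are tautological.

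In Section \ref{s:curves}, we draw a consequence for curves. It generalizes the result of \cite[Theorem 4]{COP} about $\alpha=[\A_1\times\A_{g-1}]$.

\begin{cor}\label{c:curves}
Let $2g-2+n>0$ and $\alpha\in\CH^*(\A_g)$. The class $\Tor^*(\alpha-\taut(\alpha))$ is orthogonal to all of $\CH^*(\M^{\ct}_{g,n})$ under the $\lambda_g$-pairing of $\M_{g,n}^{\ct}$.
\end{cor}

No result of \cite{CDF}, and no earlier case of the homomorphism property, is used to prove these statements. Apart from the facts needed for Definition \ref{d:taut}, the inputs are classical and are stated where they occur. We do not reprove the graph sum formulas of \cite{CDF} or the results there about the universal family.

\subsection{Sources of the method}
Sullivan \cite{Sul} used torsion sections of a torus bundle to show that a flat $\mathrm{SL}_n(\ZZ)$-bundle has vanishing rational Euler class. Lemma \ref{l:support} is a variant of his idea for semi-abelian schemes, with a character in place of a torsion section. Boundary cycles representing $\lambda_g$ were studied by Ekedahl and van der Geer \cite{EvdG}. Hecke operators were applied to the tautological classes of $\A_g$ in \cite{IL}, where the link between the homomorphism property and the $\lambda_g$-pairing for curves also appears.

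The principle that Hecke translates average to an invariant class is well known: see Venkataramana \cite{Ven} for cycles on compact quotients and Clozel, Oh, and Ullmo \cite{COU} for points. We prove the version needed here directly, by the least norm argument of Alaoglu and Birkhoff \cite{AB}.

\section{The class \texorpdfstring{$\lambda_g$}{lambda g} on level covers}\label{s:level}

\subsection{Overview}
Let $V=\ZZ^{2g}$, with symplectic form $\langle\,,\rangle$ and symplectic basis $e_1,\dots,e_g,f_1,\dots,f_g$. The group $\Sp_{2g}(\ZZ)$ is generated by the transvections
$$t_v(x)=x+\langle x,v\rangle\, v\,,\qquad v\in V\,.$$
For each $v$, we find a closed subset $S_v\subset\Abar_g(N)$ which supports $\lambda_g$ and on whose cohomology $t_v$ acts trivially. Cohomology has complex coefficients in this section.

\subsection{Toroidal compactifications}\label{s:toroidal}
We recall the standard construction, see \cite[Chapter III]{AMRT} and \cite[Theorems IV.6.7 and V.5.8]{FC}. A point $\tau$ of the Siegel space $\HH_g$ determines the abelian variety $\CC^g/V$, where the basis of $V$ is sent to the columns of $(1_g\,|\,\tau)$. For $N\geq3$, let $\Gamma(N)\subset\Sp_{2g}(\ZZ)$ be the principal congruence subgroup, $d_N$ its index, and
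$$\A_g(N)=\Gamma(N)\backslash\HH_g\,.$$

Fix a smooth projective admissible cone decomposition. It determines $\Abar_g$ and, for each $N\geq3$, a nonsingular projective compactification $\Abar_g(N)$ with a map of degree $d_N$ to $\Abar_g$. The finite group $\Sp_{2g}(\ZZ)/\Gamma(N)$ acts on $\Abar_g(N)$ and fixes the $\lambda$ classes. The universal family extends to a semi-abelian scheme
$$\pi:\G\to\Abar_g(N)\,,\qquad\operatorname{Lie}(\G)=\EE^\vee\,.$$

The variety $\Abar_g(N)$ is a finite union of nonsingular locally closed strata $O(I,\sigma)$, and the frontier of a stratum is a union of strata of smaller dimension. Here $I\subset V$ is a primitive isotropic sublattice, $\sigma\subset\Sym^2I_\RR$ is a cone of the decomposition with positive definite interior, and the pair is taken up to $\Gamma(N)$. The open stratum has $I=0$.

After a change of symplectic basis, $I$ is spanned by $e_1,\dots,e_r$. Let $D_I$ be the space of complex symmetric $g\times g$ matrices whose lower right block lies in $\HH_{g-r}$. The vector group $\Sym^2I_\CC$ acts on $D_I$ by translating the upper left $r\times r$ block. These translations commute with the action of the subgroup $P_I\subset\Sp_{2g}(\ZZ)$ which fixes $I$ pointwise. We need two features of the construction.

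\begin{enumerate}
\item[(T1)] There is a $P_I$-equivariant identification\footnote{The stabilizer of $(I,\sigma)$ in $\Gamma(N)$ acts on $I$ through a finite group of matrices congruent to $1$ modulo $N$. Since $N\geq3$, this stabilizer lies in $P_I$.}
$$O(I,\sigma)=(\Gamma(N)\cap P_I)\,\backslash\, D_I\,/\operatorname{span}_\CC(\sigma)\,.$$
\item[(T2)] The fiber of $\G$ over the point represented by $\tau\in D_I$ is $\CC^g/I^\perp$, where $I^\perp\subset V$ is embedded by the corresponding columns of $(1_g\,|\,\tau)$. These periods are the limits of the periods, with the same labels, of the nearby abelian fibers.
\end{enumerate}

\subsection{The support of \texorpdfstring{$\lambda_g$}{lambda g}}
The subgroup $I+NV\subset V$ depends only on the $\Gamma(N)$-orbit of $I$.

\begin{definition}
For $v\in V$, let $S_v\subset\Abar_g(N)$ be the union of the strata $O(I,\sigma)$ with $v\in I+NV$.
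\end{definition}

\begin{lem}\label{l:support}
The complement $W=\Abar_g(N)\smallsetminus S_v$ is open, and $\lambda_g|_W=0\in\Co^{2g}(W)$.
\end{lem}

\begin{proof}
The fiberwise exponential $\exp:\EE^\vee\to\G$ is a surjective local biholomorphism. Its kernel $\Lambda$ is therefore a complex manifold, and $\Lambda\to\Abar_g(N)$ is a local biholomorphism with fibers $\Lambda_x=\Co_1(\G_x,\ZZ)$. Over $\A_g(N)$, the level structure maps $\Lambda$ to $V/NV$, so
$$\chi(m)=e^{2\pi i\langle m,v\rangle/N}$$
is a locally constant function there. Since a divisor does not locally disconnect a complex manifold, $\chi$ extends to a locally constant function on $\Lambda$. By (T2), for $x\in O(I,\sigma)$ the restriction of $\chi$ to $\Lambda_x=I^\perp$ is the character given by the same formula.

As $I$ is primitive and $V$ is unimodular, the symplectic form identifies $V/I$ with $\operatorname{Hom}(I^\perp,\ZZ)$. Hence
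\begin{equation}\label{eq:char}
\chi|_{\Lambda_x}\text{ is trivial}\quad\Longleftrightarrow\quad v\in I+NV\quad\Longleftrightarrow\quad x\in S_v\,.
\end{equation}
In particular, $W$ is the image of the open set $\{\chi\neq1\}\subset\Lambda$, and so is open.

Define a sheaf $L$ on $\G$ as follows. Its sections over $U$ are the locally constant functions $h:\exp^{-1}(U)\to\CC$ satisfying
$$h(z+m)=\chi(m)\,h(z)$$
whenever $z$ and $m\in\Lambda$ lie in the same fiber of $\EE^\vee$. Composition with a local section of $\exp$ trivializes $L$, so $L$ is a local system of rank $1$. Evaluation at $z=0$ trivializes $L$ along the zero section $\mathsf z$ of $\G$.

For $x\in W$, the restriction of $L$ to $\G_x$ is nontrivial by \eqref{eq:char}. Topologically, $\G_x$ is a product of circles and real lines, and a nontrivial rank $1$ local system on a circle has no cohomology. By the K\"unneth formula, $\Co_c^*(\G_x,L)=0$. Thus all stalks of $R\pi_!L$ vanish over $W$, and
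$$\Co^*_c(\G|_W,L)=0\,.$$
On the other hand, the composition
$$\Co_c^{j}(W)\xrightarrow{\ \mathsf z_*\ }\Co_c^{j+2g}(\G|_W,L)\xrightarrow{\ \mathsf z^*\ }\Co_c^{j+2g}(W)$$
of the Gysin and restriction maps is multiplication by the Euler class $(-1)^g\lambda_g$ of the normal bundle $\EE^\vee$. So $\lambda_g$ annihilates $\Co_c^*(W)$, and $\lambda_g|_W=0$ by Poincar\'e duality.
\end{proof}

\begin{lem}\label{l:trivial}
The transvection $t_v$ preserves $S_v$ and acts trivially on $\Co^*(S_v)$.
\end{lem}

\begin{proof}
Let $O=O(I,\sigma)$ be a stratum of $S_v$, and choose $w\in I$ with $w\equiv v$ modulo $N$. Then $t_v$ and $t_w$ induce the same automorphism of $\Abar_g(N)$. The element $t_w$ lies in $P_I$ and acts on $D_I$ as translation by $\pm\, w\otimes w\in\Sym^2I_\CC$. By (T1), the action of the connected group $\Sym^2I_\CC$ descends to $O$. Hence $t_v$ preserves $O$ and acts trivially on $\Co^*_c(O)$.

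Filter the compact set $S_v$ by the dimension of the strata. The long exact sequences of compactly supported cohomology show that $t_v$ acts unipotently on $\Co_c^*(S_v)=\Co^*(S_v)$. Since the action has finite order, it is trivial.
\end{proof}

\subsection{Proof of Theorem \ref{t:inv}}
Let $\xi\in\Co^*(\Abar_g(N))$ and $v\in V$. By Lemma \ref{l:support}, the class $\xi\cdot\lambda_g$ vanishes on the complement of $S_v$. Its Poincar\'e dual therefore lies in the image of
$$\Co_*(S_v)\to\Co_*(\Abar_g(N))\,.$$
By Lemma \ref{l:trivial}, $t_v$ fixes this image pointwise. Hence $\xi\cdot\lambda_g$ is fixed by every $t_v$, and so by $\Sp_{2g}(\ZZ)$. \qed

\section{Hecke translates}\label{s:hecke}

\subsection{Overview}
We extend $\epsilon$ to the tower of level covers, on which $\Sp_{2g}(\QQ)$ acts. Theorem \ref{t:inv} then shows that each functional $b\mapsto\epsilon(a\cdot b)$ is Hecke invariant. Finally, we prove that a Hecke invariant functional is determined by its values on tautological classes. Cohomology has real coefficients in this section, and $\A_g(N)$ carries the Siegel metric.

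\subsection{The evaluation on level covers}
For $N\geq3$, let
$$\Alg^k_N\subset\Co^{2k}(\A_g(N))$$
be the real span of the classes of closed algebraic subvarieties of codimension $k$. These spaces form a ring $\Alg_N^*$. By taking closures, we can lift every $a\in\Alg_N^*$ to a class $\overline a\in\Co^*(\Abar_g(N))$. Set
$$\epsilon_N(a)=\frac1{d_N}\int_{\Abar_g(N)}\overline a\cdot\lambda_g\,.$$
Any cohomological lift gives the same value. Indeed, by \cite[Corollaire 8.2.8]{Del}, the kernel of restriction from a nonsingular projective variety to the complement of a closed subvariety is the Gysin image of the cohomology of a resolution of that subvariety. By \eqref{eq:boundary}, $\lambda_g$ vanishes on a resolution of the boundary. For classes pulled back from $\CH^*(\A_g)$, the projection formula gives $\epsilon_N=\epsilon$.

Let $\gamma\in\Sp_{2g}(\QQ)$. For all sufficiently divisible $M$, we have $\gamma\,\Gamma(M)\gamma^{-1}\subset\Gamma(N)$, and the action of $\gamma$ on $\HH_g$ induces a finite \'etale morphism
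$$q_\gamma:\A_g(M)\to\A_g(N)\,.$$
Since $q_\gamma$ is a local isometry between spaces of finite volume, its degree is $d_M/d_N$.

\begin{lem}\label{l:eval}
For all $a\in\Alg^*_N$, we have $\epsilon_M(q_\gamma^*a)=\epsilon_N(a)$.
\end{lem}

\begin{proof}
Blowing up in the boundary, we obtain a nonsingular projective variety $Y$ with morphisms
$$\rho:Y\to\Abar_g(M)\,,\qquad \overline q:Y\to\Abar_g(N)\,,$$
where $\rho$ is an isomorphism over $\A_g(M)$ and $\overline q$ extends $q_\gamma$. Over $\A_g(M)$, integer multiples of $\gamma$ and $\gamma^{-1}$ define isogenies between $\rho^*\G$ and $\overline q^*\G$ in both directions. Their compositions are multiplication by a positive integer.

Over a normal noetherian base, a homomorphism of semi-abelian schemes defined on a dense open set extends uniquely \cite[Proposition I.2.7]{FC}. So both isogenies extend to $Y$, with the same compositions, and they induce isomorphisms of Lie algebras. Therefore $\rho^*\lambda_g=\overline q^*\lambda_g$. Since $\rho_*\overline q^*\overline a$ is a lift of $q_\gamma^*a$,
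$$\epsilon_M(q_\gamma^*a)=\frac1{d_M}\int_Y\overline q^*(\overline a\cdot\lambda_g)=\epsilon_N(a)\,.\qedhere$$
\end{proof}

\subsection{Hecke invariance}
Form the direct limit
$$\Alg^*=\varinjlim_N\Alg^*_N$$
under the pullbacks $q_1^*$. The maps $q_\gamma^*$ define an action $a\mapsto\gamma^*a$ of $\Sp_{2g}(\QQ)$ on $\Alg^*$ by ring automorphisms. By Lemma \ref{l:eval}, the $\epsilon_N$ combine to an invariant functional $\epsilon:\Alg^*\to\RR$.

\begin{prop}\label{p:hecke}
For all $a,b\in\Alg^*$ and $\gamma\in\Sp_{2g}(\QQ)$, we have
$$\epsilon(a\cdot\gamma^*b)=\epsilon(a\cdot b)\,.$$
\end{prop}

\begin{proof}
Since $\epsilon$ is invariant, $\Sp_{2g}(\QQ)$ acts on the quotient of $\Alg^*$ by the radical of the pairing $\epsilon(a\cdot b)$. We must show that the kernel of this action is the whole group.

Let $\gamma\in\Sp_{2g}(\ZZ)$, and represent $a$ and $b$ at a common level $N$. By Theorem \ref{t:inv},
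$$\gamma^*\overline b\cdot\lambda_g=\gamma^*(\overline b\cdot\lambda_g)=\overline b\cdot\lambda_g\,.$$
Multiplying by $\overline a$ and integrating, we see that $\gamma$ lies in the kernel. So the kernel is a normal subgroup containing $\Sp_{2g}(\ZZ)$. But every proper normal subgroup of $\Sp_{2g}(\QQ)$ is contained in $\{\pm1\}$, see \cite[Chapter V]{Art}.
\end{proof}

We now return to a single level. Let $X=\A_g(3)$. For $\gamma\in\Sp_{2g}(\QQ)$, choose $M$ sufficiently divisible, and write
$$p=q_1\,,\ \ q=q_\gamma\ :\ \A_g(M)\to X\,.$$
Both maps have degree $d=d_M/d_3$. The normalized Hecke operator is
$$T_\gamma=\tfrac1d\,p_*q^*:\Alg^*_3\to\Alg^*_3\,.$$
The cover $p$ is Galois. Hence, in $\Alg^*$, the class $T_\gamma b$ is the average of the classes $\eta^*\gamma^*b$ for $\eta\in\Gamma(3)/\Gamma(M)$. By Proposition \ref{p:hecke},
\begin{equation}\label{eq:T}
\epsilon(a\cdot T_\gamma b)=\epsilon(a\cdot b)\quad\text{for all }a,b\in\Alg^*_3\,.
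\end{equation}

\subsection{Averaging}
We use two classical facts about the Siegel space.

\begin{enumerate}
\item[(S1)] \emph{Every $\Sp_{2g}(\RR)$-invariant differential form on $\HH_g$ is a polynomial in the Chern forms of $\EE$ with its Hodge metric.}
\item[(S2)] \emph{Every closed algebraic subvariety $Z\subset X$ has finite volume.}
\end{enumerate}

For (S1), the algebra of invariant forms is the cohomology ring of the compact dual of $\HH_g$, the Lagrangian Grassmannian. That ring is generated by the Chern classes of the tautological bundle \cite{Bor}, which correspond up to sign to the Chern forms of $\EE$.

For (S2), take a resolution of $Z$ and a normal crossings compactification of it. On a boundary chart $(\Delta^*)^i\times\Delta^j$, the Ahlfors-Schwarz lemma \cite{Kob} bounds the pullback of the Siegel metric by a multiple of the product of the Poincar\'e metrics. The latter has finite volume near the origin, and finitely many such neighborhoods cover the boundary.

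\begin{prop}\label{p:average}
Let $F:\Alg_3^k\to\RR$ be a linear functional such that
\begin{enumerate}
\item[\textnormal{(i)}] $F\circ T_\gamma=F$ for all $\gamma\in\Sp_{2g}(\QQ)$,
\item[\textnormal{(ii)}] $F$ vanishes on all polynomials of degree $k$ in the $\lambda$ classes.
\end{enumerate}
Then $F=0$.
\end{prop}

\begin{proof}
Extend $F$ linearly to $\Co^{2k}(X)$. By Poincar\'e duality, there are a smooth, closed, compactly supported form $\omega$ of degree $2\dim X-2k$ and a constant $C$ satisfying
\begin{equation}\label{eq:K}
\int_X\omega\wedge b=F(b)\ \text{ for all }b\in\Alg_3^k\,,\qquad\sup|\omega|\leq C\,,\qquad\sup|\nabla\omega|\leq C\,.
\end{equation}
Fix $C$, and let $K$ be the set of all such forms $\omega$. Then $K$ is nonempty and convex. Its closure $\overline K$ in the Hilbert space of $L^2$ forms on $X$ has a unique element $\omega_0$ of least norm.

\vspace{6pt}
\noindent\emph{Step 1: $\omega_0$ is invariant.}
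For $\gamma\in\Sp_{2g}(\QQ)$, let $T'=\frac1d\,q_*p^*$ act on forms. Locally, $T'\omega$ is an average of $d$ isometric copies of $\omega$. So $T'$ preserves closed compactly supported forms, preserves the two bounds in \eqref{eq:K}, and does not increase $L^2$ norms. Moreover, for $\omega\in K$ and $b\in\Alg^k_3$,
$$\int_XT'\omega\wedge b=\int_X\omega\wedge T_\gamma b=F(T_\gamma b)=F(b)$$
by (i). Hence $T'$ preserves $K$ and $\overline K$. By uniqueness, $T'\omega_0=\omega_0$. Therefore
$$(p^*\omega_0,q^*\omega_0)_{L^2}=d\,(T'\omega_0,\omega_0)_{L^2}=d\,\|\omega_0\|^2=\|p^*\omega_0\|^2=\|q^*\omega_0\|^2\,,$$
which forces $p^*\omega_0=q^*\omega_0$. In other words, the lift of $\omega_0$ to $\HH_g$ is fixed by $\gamma$. As $\Sp_{2g}(\QQ)$ is dense in $\Sp_{2g}(\RR)$, the lift is an $\Sp_{2g}(\RR)$-invariant current. Since the action on $\HH_g$ is transitive, the lift is a smooth invariant form.

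\vspace{6pt}
\noindent\emph{Step 2: $\omega_0=0$.}
The Hodge dual $*\omega_0$ is also invariant. By (S1), it is closed, and its class is a polynomial of degree $k$ in the $\lambda$ classes. Choose $\omega_j\in K$ converging to $\omega_0$ in $L^2$. By (ii),
$$\|\omega_0\|^2=\lim_{j\to\infty}\int_X\omega_j\wedge*\omega_0=F([*\omega_0])=0\,.$$

\vspace{6pt}
\noindent\emph{Step 3: $F=0$.}
The functions $|\omega_j|$ are $C$-Lipschitz and tend to $0$ in $L^2$, so they tend to $0$ at every point of $X$. They are also bounded by $C$. If $Z\subset X$ is a closed subvariety of codimension $k$, then (S2) and dominated convergence give
$$F([Z])=\int_Z\omega_j\longrightarrow0\,.$$
The classes $[Z]$ span $\Alg^k_3$.
\end{proof}

\subsection{Proof of Theorems \ref{t:source} and \ref{t:main}}
Let $\alpha\in\CH^*(\A_g)$, and let $a\in\Alg^*_3$ be the class of the pullback of $\alpha-\taut(\alpha)$. For each $k$, consider the functional $F(b)=\epsilon(a\cdot b)$ on $\Alg_3^k$. It satisfies condition (i) of Proposition \ref{p:average} by \eqref{eq:T}, and condition (ii) by Definition \ref{d:taut}. Hence $F=0$, and
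\begin{equation}\label{eq:radical}
\epsilon(\alpha\cdot\beta)=\epsilon(\taut(\alpha)\cdot\beta)\quad\text{for all }\alpha,\beta\in\CH^*(\A_g)\,.
\end{equation}
Applying \eqref{eq:radical} twice, we find, for every $\delta\in\R^*(\A_g)$,
$$\epsilon(\alpha\cdot\beta\cdot\delta)=\epsilon(\taut(\alpha)\cdot\beta\cdot\delta)=\epsilon(\taut(\alpha)\cdot\taut(\beta)\cdot\delta)\,.$$
By Definition \ref{d:taut}, this means $\taut(\alpha\cdot\beta)=\taut(\alpha)\cdot\taut(\beta)$. Since $\taut(1)=1$, Theorem \ref{t:main} follows. Theorem \ref{t:source} is the case in which $\alpha=[\J_g]$ and $\beta$ is one of the listed product cycles. \qed

\section{Torelli pullbacks}\label{s:curves}

\subsection{Proof of Corollary \ref{c:curves}}
The morphism $\Tor:\M_{g,n}^{\ct}\to\A_g$ is proper. It extends, compatibly with the Hodge bundles, to a morphism from $\Mbar_{g,n}$ to the second Voronoi compactification \cite{Nam}, on which we may compute $\epsilon$. Let $a=\alpha-\taut(\alpha)$ and $\xi\in\CH^*(\M_{g,n}^{\ct})$. By the projection formula and \eqref{eq:radical},
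$$\int_{\Mbar_{g,n}}\overline{\Tor^*(a)\cdot\xi}\cdot\lambda_g=\epsilon\big(\Tor_*(\Tor^*(a)\cdot\xi)\big)=\epsilon(a\cdot\Tor_*\xi)=0\,,$$
as claimed. \qed

\subsection{Product cycles}
The computer calculations of \cite[Section 3.6]{CDF} give, in the cases of Theorem \ref{t:source}, an equality of Chow classes on $\M_g^{\ct}$. This equality can also be recovered without a computer, but here we do rely on a result of \cite{CDF}.

\begin{rem}
Torelli pullbacks of product cycles lie in $\R^*(\M_g^{\ct})$ by \cite[Theorem 5]{CDF}. The $\lambda_g$-pairing has no kernel in $\R^{2g-3}(\M_g^{\ct})\cong\QQ$, and none in $\R^{2g-4}(\M_g^{\ct})$ by \cite[Theorem 4]{CLS}. Corollary \ref{c:curves} therefore gives
$$\Tor^*(\alpha)=\Tor^*(\taut(\alpha))\in\CH^*(\M_g^{\ct})$$
for $\alpha=[\A_3\times\A_3]$, and for $\alpha=[\A_2\times\A_{g-2}]$ in every genus $g\geq2$. The latter equality was checked for $g\leq8$ and predicted for all $g$ in \cite[Section 3.6]{CDF}.
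\end{rem}

\end{document}
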